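\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cs}{\operatorname{cs}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\bt}{\mathbf{t}}

\title[Virtually exotic convex projective structures]{Virtually Exotic Convex Projective Structures on Hyperbolic 3-Manifolds}
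\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $N$ we construct a closed hyperbolic $3$-manifold with $N$ convex projective structures, no two of which can be deformed to each other in any finite cover. As a consequence, there is a strictly convex divisible domain in $\RP^3$ that is not divided by any deformation of a hyperbolic lattice. The structures come from bending hyperbolic cone-manifolds along pairs of pants that share their boundary, and they are told apart by Chern--Simons invariants.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An open set $\Omega\subset\RP^d$ is \emph{properly convex} if it is bounded and convex in some affine chart, and \emph{strictly convex} if in addition there is no segment in its boundary. A discrete group $\Gamma\subset\PGL_{d+1}(\R)$ \emph{divides} $\Omega$ if it preserves $\Omega$ with compact quotient, and $\Omega$ is then called \emph{divisible}. A \emph{convex projective structure} on a closed manifold $M$ is an identification of $M$ with such a quotient, where $\Gamma$ is torsion-free. The isotopy classes of these structures form the deformation space $\mathfrak C(M)$.

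The basic example is the ellipsoid, which is divided by the uniform lattices of $\mathrm{PO}(d,1)$. By theorems of Koszul \cite{Kos} and Benoist \cite{Ben04,Ben05}, every continuous deformation of such a lattice in $\PGL_{d+1}(\R)$ divides a strictly convex domain. Call the domains obtained in this way \emph{deformations of the ellipsoid}. Is every strictly convex divisible domain of this kind?

For $d=2$ the answer is yes, by Goldman \cite{Gol}. For $d\geq4$ it is no: Benoist \cite{Ben06a} and Kapovich \cite{Kap} found strictly convex domains whose dividing groups are not virtually isomorphic to hyperbolic lattices (see the surveys \cite{CLM,KP}). No obstruction of that sort exists for $d=3$, because geometrization provides every closed strictly convex projective $3$-manifold with a hyperbolic metric. Since a domain remembers its dividing group only up to commensurability, the question becomes whether each convex projective structure on a closed hyperbolic $3$-manifold can be deformed to the hyperbolic structure \emph{in some finite cover}. Our main result settles this remaining case.

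\begin{theorem}\label{t:main}
For every $N\geq2$ there is a closed orientable hyperbolic $3$-manifold $M$ with $N$ strictly convex projective structures having the following property. For every finite cover $M'\to M$, the holonomies of the lifted structures lie in $N$ distinct connected components of $\Hom(\pi_1M',\PGL_4(\C))$. In particular, $\mathfrak C(M')$ has at least $N$ components for every $M'$.
\end{theorem}

\begin{corollary}\label{c:domain}
There is a strictly convex divisible domain in $\RP^3$ that is not a deformation of the ellipsoid.
\end{corollary}

The closest earlier result was announced by Ballas, Danciger, Lee and Marquis \cite{BDLM}. They show that many Dehn fillings of a one-cusped manifold, under hypotheses that include infinitesimal projective rigidity, carry a second convex projective structure that is not a deformation of the hyperbolic one. The discovery that $\mathfrak C(M)$ can be disconnected for hyperbolic $M$ is therefore theirs. Rigidity need not pass to finite covers, however. For instance, an immersed totally geodesic surface may lift to an embedded one, along which the cover can be bent. To our knowledge, both the persistence in all finite covers and the unbounded number of components in Theorem \ref{t:main} are new, and our proof is independent of \cite{BDLM}. Disconnected deformation spaces were known earlier for certain non-hyperbolic Coxeter orbifolds \cite{Ben06b,Mar}.

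Our starting point is the work of Ballas and Marquis \cite{BM}. They apply the bending of Johnson and Millson \cite{JM} to totally geodesic hypersurfaces that run into cusps, such as a pair of pants in the Whitehead link complement. They then read off the geometry of each end from a one-dimensional structure transverse to the hypersurfaces. We bend along many pairs of pants running into the same ends, after opening the cusps so that the pants have boundary length $\ell>0$. The transverse structure is now a projective structure on a circle. We choose the bending parameters so that this circle is the standard one, and the end can then be filled in.

Bending can correct the angle by which a meridian rotates, but not the distance $s(\ell)$ by which it translates. Thus each zero of the \emph{shear} $s$ gives a convex projective structure, always on the same closed manifold. By assembling Dehn fillings of a branched cover of the Borromean rings, we can give $s$ nearly any shape. The Chern--Simons invariants at two zeros differ by
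\[
\pm\frac{12}{\pi^2}\int_{\ell_0}^{\ell_1}s(\ell)\,d\ell\pmod{\Z}.
\]
If the two structures were connected in a finite cover, this number would be rational. We do not prove that it is irrational. Instead we use the $K$-theory of number fields to bound its denominator independently of the cover, and we show that the bound fails for suitable examples.

Bending along half-hypersurfaces with a common boundary goes back to Gromov and Thurston \cite{GT}. It was developed in projective geometry by Kapovich \cite{Kap} and by Blayac and Viaggi \cite{BV}; see also \cite{MST,Mon}. The formula above is a version of one of Kirk and Klassen \cite{KK}. The use of $K_3$ to study rationality of Chern--Simons invariants follows Neumann and Yang \cite{NY}.

\begin{remark}
The construction relies on the flexibility of Dehn filling. It says nothing about whether $\mathfrak C(M)$ is connected for hyperbolic manifolds of dimension at least $4$.
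\end{remark}

Section \ref{s:prelim} collects a convexity criterion and the facts we need about Chern--Simons invariants and rational points. Section \ref{s:bending} describes the bending construction, and Section \ref{s:cs} computes its effect on the Chern--Simons invariant. Section \ref{s:blocks} constructs the building blocks. They are assembled in Section \ref{s:examples}, where Theorem \ref{t:main} and Corollary \ref{c:domain} are proved.

\section{Preliminaries}\label{s:prelim}

\subsection{A criterion for convexity}
A function on an open subset of $\R^4$ is \emph{locally strongly convex} if, near each point, it remains convex after subtracting $\varepsilon|\cdot|^2$ for some $\varepsilon>0$. The following criterion is due to Koszul \cite{Kos}; see also \cite{CLT}. We include the argument because our functions will not be of class $C^2$.

\begin{proposition}\label{p:koszul}
Let $M$ be a closed connected $3$-manifold, let $\rho:\pi_1M\to\GL_4(\R)$, and let $\Phi:\widetilde M\to\R^4\smallsetminus\{0\}$ be continuous and $\rho$-equivariant. Suppose that
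\[
\widehat\Phi:\widetilde M\times\R_{>0}\to\R^4,\qquad (x,a)\mapsto a\Phi(x),
\]
is a local homeomorphism, and that $\psi(x,a)=-\log a$ is locally strongly convex in the charts given by $\widehat\Phi$. Then $M$ has a convex projective structure with holonomy $\rho$.
\end{proposition}

\begin{proof}
Give $X=\widetilde M\times\R_{>0}$ the affine structure pulled back by $\widehat\Phi$. The group $\pi_1M\times2^{\Z}$ acts affinely, freely, properly and cocompactly on $X$, and it changes $\psi$ by constants. Fix an invariant Riemannian metric. By cocompactness there is $\delta>0$ such that every non-constant affine geodesic $c$ defined at time $t$ extends for a further time $\delta/|c'(t)|$, and satisfies $(\psi\circ c)''\geq\delta|c'|^2$ as distributions. If $c$ ceases to exist at a finite time $t_0$, then $(\psi\circ c)''\geq\delta^3/(t_0-t)^2$, so $\psi\circ c\to+\infty$.

Fix $p\in X$. The set of points joined to $p$ by an affine segment is open. To see that it is closed, let $c_j:[0,1]\to X$ be segments from $p$ whose endpoints converge to $p'$. Their initial velocities converge to $\widehat\Phi(p')-\widehat\Phi(p)$. Let $c$ be the maximal geodesic from $p$ with this velocity. By convexity the functions $\psi\circ c_j$ have a common upper bound, which also bounds $\psi\circ c$ wherever it is defined in $[0,1]$. So $c$ is defined on $[0,1]$, and $c(1)=p'$.

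Any two points of $X$ are therefore joined by a segment. Hence $\widehat\Phi$ is a homeomorphism onto an open convex cone. On this cone $e^{-\psi}$ is positive and homogeneous of degree one with convex superlevel sets, so it is concave. It would be constant on any complete line in the cone, contrary to strong convexity. So the cone contains no line, and it projects to a properly convex domain equivariantly homeomorphic to $\widetilde M$.
\end{proof}

\subsection{Chern--Simons invariants}
Let $M$ be a closed oriented $3$-manifold, and let $\Ad:\PGL_4\to\SL_{16}$ be the action by conjugation on $4\times4$ matrices. For $\rho:\pi_1M\to\PGL_4(\C)$ the flat bundle of $\Ad\rho$ is topologically trivial. If $A$ is its connection form in a trivialization, put
\[
\cs(\rho)=\frac1{8\pi^2}\int_M\tr\Big(A\wedge dA+\frac23A\wedge A\wedge A\Big)\in\C/\Z .
\]
We use the following standard properties \cite{CS,DHZ}. Here $\SL=\bigcup_m\SL_m$, and groups carry the discrete topology when we take homology.
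\begin{itemize}
\item[(C1)] The invariant is constant on connected components of $\Hom(\pi_1M,\PGL_4(\C))$. Passing to a finite cover multiplies it by the degree.
\item[(C2)] Suppose that an $\SL_{16}(\C)$-connection over $[0,1]\times M$ with curvature $\mathcal F$ restricts at the two ends to the flat connections of $\Ad\rho_0$ and $\Ad\rho_1$. Then $\cs(\rho_1)-\cs(\rho_0)=\frac1{8\pi^2}\int\tr(\mathcal F\wedge\mathcal F)$.
\item[(C3)] We have $\cs(\rho)=\hat c((\Ad\rho)_*[M])$ for a homomorphism $\hat c:H_3(\SL(\C);\Z)\to\C/\Z$ whose imaginary part is a non-zero multiple of the Borel class.
\end{itemize}
We also need two results about a number field $k$. Let $w_2(k)$ be the largest $m$ such that $\mathrm{Gal}(k(e^{2\pi i/m})/k)$ has exponent at most $2$.
\begin{itemize}
\item[(K1)] If the Borel class vanishes on the image of $\xi\in H_3(\SL(k);\Z)$ under every embedding $k\to\C$, then $\xi$ has finite order \cite{Bor}.
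\item[(K2)] The torsion subgroup of $H_3(\SL(k);\Z)$ is killed by $2w_2(k)$. Indeed, this holds for $K_3(k)$ by work of Merkurjev--Suslin and Levine \cite[\S VI.5]{Wei}, and $H_3(\SL(k);\Z)$ is the quotient of $K_3(k)$ by a subgroup killed by $2$ \cite[\S5]{Sus}.
\end{itemize}

Two representations of $\pi_1M$ are \emph{virtually connected} if their restrictions to some finite index subgroup $\Gamma'$ lie in the same component of $\Hom(\Gamma',\PGL_4(\C))$. This is an equivalence relation, and conjugate representations are virtually connected.

\begin{proposition}\label{p:order}
There is an absolute constant $C$ with the following property. If $k\subset\C$ is a number field and $\rho_0,\rho_1:\pi_1M\to\PGL_4(k)$ are virtually connected, then $\cs(\rho_1)-\cs(\rho_0)$ has order at most $C[k:\Q]^2$ in $\C/\Z$.
\end{proposition}

\begin{proof}
Let $\xi=(\Ad\rho_1)_*[M]-(\Ad\rho_0)_*[M]\in H_3(\SL(k);\Z)$. An embedding $\iota:k\to\C$ extends to an automorphism of $\C$. The variety $\Hom(\Gamma',\PGL_4(\C))$ is defined over $\Q$, and its connected components are the same in the usual and Zariski topologies. So this automorphism permutes them, and $\iota\rho_0$ and $\iota\rho_1$ are virtually connected. By (C1) and (C3), $\hat c(\iota_*\xi)$ has finite order, so its imaginary part vanishes. Now (K1) and (K2) show that $\xi$, and hence $\hat c(\xi)$, is killed by $2m$, where $m=w_2(k)$.

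The group $\mathrm{Gal}(k(e^{2\pi i/m})/k)$ has index at most $[k:\Q]$ in $(\Z/m)^\times$ and lies in its $2$-torsion subgroup. Writing $m=\prod p^a$, we get
\[
\prod_{p\mid m}\frac{p^{a-1}(p-1)}2\leq2[k:\Q].
\]
For all but finitely many prime powers, the corresponding factor is at least $p^{a/2}$. Thus $\sqrt m$ is bounded by an absolute constant times $[k:\Q]$.
\end{proof}

\subsection{Rational values of smooth functions}
The next lemma is a simple case of the determinant method of Bombieri and Pila \cite{BP}. For a smooth function $f$, let $\mathcal W(f)$ be the Wronskian of the $42$ functions $x^a$ and $x^af(x)$, where $0\leq a\leq20$.

\begin{lemma}\label{l:det}
Let $f_1,\dots,f_R$ be smooth real functions near $x_0$, with $\mathcal W(f_j)(x_0)\neq0$ for all $j$. For every large integer $H$ there is an integer $m$ with $|m-Hx_0|\leq42R$ such that no $f_j(m/H)$ is a rational number with denominator at most $H^{10}$.
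\end{lemma}

\begin{proof}
If the conclusion fails for $H$, then one function $f=f_j$ takes such values at $42$ points $x_1<\dots<x_{42}$ of the form $m/H$, all within $42R/H$ of $x_0$. Let $\delta$ be the determinant of the values of our $42$ functions at these points. Taking divided differences gives
\[
\delta=\Big(\frac{\mathcal W(f)(x_0)}{0!\,1!\cdots41!}+o(1)\Big)\prod_{a<b}(x_b-x_a),
\]
so for large $H$ we have $\delta\neq0$ and $\delta=O(H^{-861})$. Now multiply the row of each $x_b$ by the denominator of $f(x_b)$, and the columns of $x^a$ and $x^af$ by $H^a$. The result is an integer matrix, so $|\delta|\geq H^{-420}H^{-420}=H^{-840}$. This is impossible for large $H$.
\end{proof}

\section{Bending along a book}\label{s:bending}

This section treats bending along totally geodesic surfaces that meet along a link, like the pages of a book. We first deform the holonomy of the link complement. We then find parameters for which the structure extends over the link and is convex.

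\subsection{Books}
Let $\HH^3=\{x_1^2+x_2^2+x_3^2-x_4^2=-1,\ x_4>0\}$ in $\R^4=\R^2\oplus\R^{1,1}$. The \emph{model tube} is $(0,r_0)\times\C$, with coordinates $r$ and $\zeta=z+i\phi$, and with the metric and orientation pulled back by
\begin{equation}\label{e:tube}
(r,\zeta)\mapsto(\sinh r\cos\phi,\ \sinh r\sin\phi,\ \cosh r\sinh z,\ \cosh r\cosh z).
\end{equation}
It is the universal cover of a punctured neighborhood of a geodesic.

Let $M$ be a closed connected oriented $3$-manifold and $L\subset M$ a link with three components. Let $F_1,\dots,F_n$ be disjoint, cooriented, properly embedded surfaces in $M\smallsetminus L$, called \emph{pages}. Given $\ell>0$, $s\in\R$ and $\theta_1,\dots,\theta_n\in(0,\pi/2)$, put $\Theta_j=\theta_1+\dots+\theta_j$. A \emph{book metric} with \emph{length} $\ell$, \emph{shear} $s$ and \emph{angles} $\theta_j$ is a hyperbolic metric on $M\smallsetminus L$ such that:
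\begin{itemize}
\item each component of $L$ has a punctured neighborhood that is isometric, preserving orientation, to the quotient of the model tube by
\[
\lambda:\zeta\mapsto\zeta+\ell,\qquad \mu:\zeta\mapsto\zeta+s+i\Theta_n,
\]
where $\mu$ is the meridian;
\item each $F_j$ is totally geodesic and meets each of these neighborhoods in the image of $\{\phi=\Theta_j\}$, cooriented by increasing $\phi$.
\end{itemize}
When $s=0$, this is a cone metric on $M$ with angle $\Theta_n$ along $L$.

\subsection{Bending the holonomy}
For a plane $P\subset\HH^3$ with normal vector $\nu$, let $c_P(t)\in\GL_4(\R)$ fix $\nu^\perp$ pointwise and multiply $\nu$ by $e^t$. Let $\dev$ and $\rho$ be the developing map and holonomy of a book metric, and let $\bt=(t_1,\dots,t_n)\in\R^n$.

Choose a base point $o$, off the pages, in the universal cover of $M\smallsetminus L$. A generic path from $o$ to $x$ crosses lifts of pages $F_{j_1},\dots,F_{j_m}$ in turn, and these develop into planes $P_1,\dots,P_m$. Put
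\[
b(x)=c_{P_1}(\pm t_{j_1})\cdots c_{P_m}(\pm t_{j_m}),\qquad
\Phi_\bt(x)=b(x)\dev(x),\qquad \rho_\bt(\gamma)=b(\gamma o)\rho(\gamma),
\]
where the signs are those of the crossings. The lifts of the pages are disjoint and separating, so $b(x)$ does not depend on the path. The map $\Phi_\bt$ extends continuously over the pages and is equivariant under the representation $\rho_\bt$. This is the bending of \cite{JM} and \cite[\S3]{BM}, without the normalization of determinants.

Let $R_\theta$ be the rotation of $\R^2$ by $\theta$, let $B_z$ be the boost of $\R^{1,1}$ with eigenvalues $e^{\pm z}$, and set
\[
D_t=\begin{pmatrix}1&0\\0&e^t\end{pmatrix},\qquad G_0=I,\qquad G_j=R_{\theta_1}D_{t_1}\cdots R_{\theta_j}D_{t_j}.
\]
The bending matrix of the plane $\phi=\Theta_j$ is $R_{\Theta_j}D_{t_j}R_{-\Theta_j}\oplus I$. Hence, in suitable linear coordinates near each component of $L$,
\begin{gather}
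\Phi_\bt=(G_{j-1}R_{-\Theta_{j-1}}\oplus I)\circ\dev\quad\text{for }\Theta_{j-1}\leq\phi\leq\Theta_j,\label{e:local}\\
\rho_\bt(\lambda)=I\oplus B_\ell,\qquad\rho_\bt(\mu)=G_n\oplus B_s,\label{e:periph}
\end{gather}
where $\dev$ is given by \eqref{e:tube}.

\subsection{Extending the projective structure}
The matrices $R_\theta$ and $D_t$ act on the circle of rays in $\R^2$. Lift them to homeomorphisms of $\R$ by requiring $\widetilde R_\theta(x)=x+\theta$ and $\widetilde D_t(0)=0$, and lift products factor by factor. All these lifts commute with translation by $\pi$. We say that $\bt$ is \emph{closing} if $G_n=I$ and $\widetilde G_n(0)=2\pi$.

\begin{proposition}\label{p:convex}
If $s=0$ and $\bt$ is closing, then $\rho_\bt$ factors through $\pi_1M$ and is the holonomy of a convex projective structure on $M$.
\end{proposition}

\begin{proof}
By \eqref{e:periph} the meridians have trivial image. So $\Phi_\bt$ descends to the complement of the preimage $\widetilde L$ of $L$ in $\widetilde M$, and by \eqref{e:local} it extends continuously over $\widetilde L$.

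The convex sector $S_j=G_{j-1}\{0\leq\arg\leq\theta_j\}$ runs from angle $\widetilde G_{j-1}(0)$ to angle $\widetilde G_j(0)$. Since $\bt$ is closing, $S_1,\dots,S_n$ tile $\R^2$. Define $h(w)=|G_{j-1}^{-1}w|^2$ for $w\in S_j$. In the coordinates $w=G_j(a,b)$ we have $h=a^2+e^{2t_j}b^2$ on $S_j$ and $h=a^2+b^2$ on $S_{j+1}$, with indices modulo $n$. The common ray lies in $\{b=0\}$, so $h$ is of class $C^1$. By \eqref{e:local}, $\Phi_\bt$ maps a neighborhood of a point of $\widetilde L$ homeomorphically onto an open subset of
\[
\{Q=-1,\ x_4>0\},\qquad Q=h(x_1,x_2)+x_3^2-x_4^2 .
\]
The same description holds at the other points of $\widetilde M$, where $h$ is made of one or two quadratic forms.

It follows that $\widehat\Phi_\bt$ is a local homeomorphism, and that $\psi=-\frac12\log(-Q)$ in its charts. Locally $Q$ is $C^1$ and agrees with a Lorentzian form on each of finitely many convex polyhedral regions. For such a form, the Hessian of $\psi$ at a point $x$ with $\langle x,x\rangle=-1$ is $v\mapsto\langle v,v\rangle+2\langle x,v\rangle^2$, which is positive definite. Thus $\psi$ is locally strongly convex, and Proposition \ref{p:koszul} applies.
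\end{proof}

Closing parameters exist when the angles are arranged symmetrically, however large their sum.

\begin{lemma}\label{l:closing}
Suppose that $n=2m$, that $\theta_j=\theta_{m+1-j}=\theta_{m+j}$ for $1\leq j\leq m$, and that $\Theta_n>2\pi$. Then there is a closing $\bt$ with entries in $\{0,t,-t\}$, where $e^t$ has degree at most $n$ over the field generated by the $\cos\theta_j$ and $\sin\theta_j$.
\end{lemma}

\begin{proof}
Put $A_t=R_{\theta_1}D_tR_{\theta_2}\cdots D_tR_{\theta_m}$ and $T=\mathrm{diag}(1,-1)$. Since $\theta_1,\dots,\theta_m$ is a palindrome,
\[
TA_t^{\top}T=A_t,\qquad TA_t^{-1}T=A_{-t},\qquad \widetilde A_{-t}(x)=-\widetilde A_t^{-1}(-x).
\]
The first identity says that the off-diagonal entries of $A_t$ are opposite.

We have $\widetilde A_0(0)=\Theta_n/2>\pi$. As $t\to-\infty$, the map $\widetilde D_t$ tends to $0$ locally uniformly on $(-\pi/2,\pi/2)$, so $\widetilde A_t(0)\to\theta_1<\pi$. Choose $t$ with $\widetilde A_t(0)=\pi$. The lower left entry of $A_t$ vanishes, so $A_t$ is diagonal and $A_{-t}=A_t^{-1}$. Also $\widetilde A_t(-\pi)=0$, which gives $\widetilde A_{-t}(0)=\pi$ and $\widetilde A_t\widetilde A_{-t}(0)=2\pi$. Therefore
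\[
\bt=(t,\dots,t,0,-t,\dots,-t,0),
\]
with zeros in positions $m$ and $2m$, is closing. Finally, the lower left entry of $A_t$ is a polynomial in $e^t$ of degree less than $m$, with constant term $\sin\theta_1\cos\theta_2\cdots\cos\theta_m\neq0$.
\end{proof}

\section{Chern--Simons invariants in terms of shear}\label{s:cs}

We now compare two structures given by Proposition \ref{p:convex}, assuming that their book metrics are joined by a path along which the shear need not vanish. The answer does not involve the angles or the bending parameters.

\begin{theorem}\label{t:cs}
Fix $M$, $L$ and the pages. For $\ell\in[\ell_0,\ell_1]$, suppose given a book metric of length $\ell$ and shear $s(\ell)$, such that the bent holonomies $\rho_{\ell,\bt}$ depend smoothly on $(\ell,\bt)$. Suppose that $s(\ell_0)=s(\ell_1)=0$ and that $\bt_0,\bt_1$ are closing at $\ell_0,\ell_1$ respectively. Then
\[
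\cs(\rho_{\ell_1,\bt_1})-\cs(\rho_{\ell_0,\bt_0})=\pm\frac{12}{\pi^2}\int_{\ell_0}^{\ell_1}s(\ell)\,d\ell\quad\text{in }\C/\Z .
\]
\end{theorem}

\begin{proof}
Choose a smooth path $(\ell(\tau),\bt(\tau))$, $\tau\in[0,1]$, from $(\ell_0,\bt_0)$ to $(\ell_1,\bt_1)$, constant near its endpoints. The complexified representations define a rank $4$ bundle $E$ over $[0,1]\times(M\smallsetminus L)$, with a flat connection on each slice. We will modify these connections near $L$ and extend them over $[0,1]\times M$.

Let $\mathbb D\times S^1$ be a tubular neighborhood of a component of $L$, with radial coordinate $r$ and angular coordinates $x,y\in\R/\Z$ along $\mu,\lambda$. By \eqref{e:periph}, the eigenspaces of the holonomy of $\lambda$ give a splitting $E=E_+\oplus E_-\oplus E_0$ over the punctured neighborhood, parallel on each slice.

The line bundles $E_\pm$ can be trivialized so that their slice connections are $d\mp(s\,dx+\ell\,dy)$. Extend them trivially over $[0,1]\times\mathbb D\times S^1$ and give them the connections
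\[
d\mp\eta,\qquad \eta=\chi(r)\,s\,dx+\ell\,dy,
\]
where $\chi=0$ near the center of $\mathbb D$ and $\chi=1$ near its boundary. For $\tau$ near $0$ or $1$ we have $s=0$, so these are the flat extensions.

Since $\lambda$ acts trivially on $E_0$, this bundle and its slice connections are pulled back from $[0,1]\times(\mathbb D\smallsetminus\{0\})$. For $\tau$ near $0$ or $1$ the meridian also acts trivially, and $E_0$ extends flatly over $\mathbb D$. Thus $E_0$ is defined outside a ball in the interior of $[0,1]\times\mathbb D$. As the complexification of a real bundle, it has vanishing first Chern class on the boundary sphere, so it extends over the ball. Choose a connection on the extension that agrees with the slice connections outside the ball, and pull it back to $[0,1]\times\mathbb D\times S^1$.

Using a partition of unity, extend the direct sum of these connections over the rest of $[0,1]\times M$, without changing the slice connections there. Let $\mathcal F$ be the curvature. Outside the tubes every entry of $\mathcal F$ is divisible by $d\tau$, so products of two entries vanish. Such products also vanish for $E_0$, which is pulled back from a $3$-manifold. Hence $\tr\mathcal F\wedge\tr\mathcal F=0$ everywhere, and $\tr(\mathcal F\wedge\mathcal F)$ is supported in the tubes, where it equals
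\[
2\,d\eta\wedge d\eta=4\chi'(r)\,s\,\frac{d\ell}{d\tau}\;dr\wedge dx\wedge d\tau\wedge dy .
\]
The three tubes are oriented alike, so $\int\tr(\mathcal F\wedge\mathcal F)=\pm12\int s\,d\ell$. For the induced connection on $E\otimes E^*$, the corresponding form is $8\tr(\mathcal F\wedge\mathcal F)-2\tr\mathcal F\wedge\tr\mathcal F$. The theorem follows from (C2).
\end{proof}

\section{Geometry of the blocks}\label{s:blocks}

In this section we construct the pieces that will lie between consecutive pages. All of them come from Dehn fillings of a single manifold $W$. The main result is Proposition \ref{p:dense}, which says that combinations of their shears approximate any function.

\subsection{A manifold with six cusps}
Realize the Borromean rings as ellipses $C_1,C_2,C_3$ in the three coordinate planes, numbered so that the flat disk bounded by $C_1$ meets $C_2$ twice and misses $C_3$. Let $W$ be the $3$-fold cyclic cover of $S^3\smallsetminus(C_1\cup C_3)$ branched along $C_2$. All linking numbers vanish, so $W$ has three ends over $C_1$ and three over $C_3$, and meridians and longitudes lift to each end. The preimage $F$ of the open disk is connected, has Euler characteristic $-1$, and has one longitudinal end in each end over $C_1$. It is thus a thrice-punctured sphere.

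The coordinate planes cut $S^3$ into eight cubes. Each has faces $I_j$ and $O_j$, inside and outside $C_j$ in the plane of $C_j$. Give the edges along $C_1,C_2,C_3$ dihedral angles $\alpha/2$, $\pi/3$, $\gamma/2$, and give all other edges right angles. For $\alpha,\gamma\in(0,\pi)$ this is realized by a hyperbolic Lambert cube, and as $\alpha,\gamma\to0$ the two corresponding edges shrink to ideal vertices \cite{Kel,Thu}. We obtain cone metrics on $W$, with cone angles $\alpha$ over $C_1$ and $\gamma$ over $C_3$, which converge to a complete metric of finite volume. In all of them $F$ is totally geodesic.

In the cone metrics the longitudes act as pure translations. Let $\ell$ and $v$ be their lengths over $C_1$ and $C_3$. Then $\ell/4$ is the distance from $I_3$ to $O_2$, and $v/4$ is the distance from $I_2$ to $O_1$. The Gram matrix of the faces $I_3,O_2,I_2,O_1,I_1$ is tridiagonal, with ones on the diagonal and adjacent entries
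\[
-\cosh(\ell/4),\quad-1/2,\quad-\cosh(v/4),\quad-\cos(\alpha/2).
\]
Its determinant vanishes, and so does that of $O_1,I_2,O_2,I_3,O_3$. This gives $\alpha=\alpha(\ell,v)$ and $\gamma=\alpha(v,\ell)$, where $\alpha(\cdot,\cdot)$ is the holomorphic function near $0\in\C^2$ defined by $\alpha(0,0)=0$ and
\begin{equation}\label{e:alpha}
\sin\frac{\alpha(\ell,v)}2=\frac{2\sinh(\ell/4)\cosh(v/4)}{\sqrt{1+4\sinh^2(\ell/4)}} .
\end{equation}
We record the expansions
\begin{equation}\label{e:expand}
\alpha(\ell,v)=\alpha(\ell,0)+\tfrac18\sinh(\ell/4)\,v^2+O(v^4),\qquad
\alpha(v,\ell)=v\cosh(\ell/4)+O(v^3).
\end{equation}

\subsection{Dehn fillings}
We use Thurston's deformation theorem in the following form; see \cite[Chapters 4 and 5]{Thu}, \cite{NZ} and \cite[Appendix B]{BoP}. For $Z$ near $0\in\C^6$ there is a holomorphic family of representations $\varrho_Z:\pi_1W\to\SL_2(\C)$, where $\varrho_0$ lifts the complete holonomy, with these properties.
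\begin{itemize}
\item The $j$-th longitude has complex length $Z_j$, and the $j$-th meridian has complex length $U_j(Z)$, a holomorphic function vanishing at $0$.
\item Every representation near $\varrho_0$ is conjugate to some $\varrho_Z$, and its conjugacy class is determined by the traces of the longitudes.
\item $\varrho_Z$ is the holonomy of a hyperbolic metric on $W$. On a compact core these metrics converge smoothly to the complete one as $Z\to0$. If $Z_j\neq0$, the $j$-th end beyond the core is the quotient of a model tube by the translations $Z_j$ and $U_j$.
\item If $pU_j+qZ_j=2\pi i$ with $p,q$ coprime integers, the metric extends smoothly over the $(p,q)$ Dehn filling of that end.
\end{itemize}

Take $Z=(\ell,\ell,\ell,v,v,v)$. Orient the meridians and longitudes invariantly under the deck group, so that in the cone metrics above $U_j=i\alpha(\ell,v)$ over $C_1$ and $U_j=i\alpha(v,\ell)$ over $C_3$. These formulas hold on an open set of real $(\ell,v)$, hence on a small complex bidisk $|\ell|,|v|<\varepsilon$. The meridians over $C_1$ determine a coorientation of $F$.

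\begin{lemma}\label{l:page}
If $\varepsilon$ is small, $\ell\in(0,\varepsilon)$ and $|v|<\varepsilon$, then $F$ is isotopic to a totally geodesic surface. This surface meets each tube over $C_1$ in a single annulus on which $\phi$ is constant, and it is the interior of the hyperbolic pair of pants with boundary lengths $\ell,\ell,\ell$.
\end{lemma}

\begin{proof}
The three boundary curves of $F$ have traces $\pm2\cosh(\ell/2)$, with the same signs as for $\varrho_0$. These traces determine the restriction of $\varrho_Z$ to $\pi_1F$ up to conjugacy, so the restriction is Fuchsian. Its invariant plane $P$ tends to that of $\varrho_0$ as $Z\to0$.

The signed distance to $P$, composed with the developing map, descends to a fixed neighborhood of the part of $F$ in the compact core. It is $C^1$-close to the signed distance to $F$ in the complete metric. Its zero set is therefore an embedded totally geodesic surface, isotopic to that part of $F$. The plane $P$ contains the axes of the boundary curves. So $\phi$ is constant on each boundary circle of the zero set, and the surface continues through the tube as an annulus ending on a geodesic of length $\ell$.
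\end{proof}

Fix such an $\varepsilon$, small enough that $|\alpha(v,\ell)/v-1|<1/2$ on the bidisk. Fix also a compact interval $J\subset(0,\varepsilon)$ on which $0<\alpha(\ell,0)<\pi/2$. For a slope $\sigma=(p,q)$, the filling equation at the ends over $C_3$ is
\begin{equation}\label{e:fill}
ip\,\alpha(v,\ell)+qv=2\pi i,\qquad\text{that is,}\qquad v=\frac{2\pi i}{q+ip\,\alpha(v,\ell)/v}.
\end{equation}
When $|p|+|q|$ is large, the right side is a contraction of $\{|v|\leq\varepsilon/2\}$. So there is a unique solution $v_\sigma(\ell)$ in that disk. It is holomorphic in $\ell$ and tends uniformly to $0$ as $\sigma\to\infty$. For $\ell\in J$, define real numbers $s_\sigma(\ell)$ and $\theta_\sigma(\ell)$ by
\[
s_\sigma(\ell)+i\theta_\sigma(\ell)=i\alpha(\ell,v_\sigma(\ell)).
\]
Fix disjoint horospherical cusp sections in the complete metric on $W$. Call $\sigma$ \emph{admissible} if it is large enough for the above, if $0<\theta_\sigma<\pi/2$ on $J$, and if its length on the sections over $C_3$ exceeds $2\pi$. All but finitely many slopes are admissible.

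Let $W_\sigma$ be the result of filling the three ends over $C_3$ along $\sigma$. For $\ell\in J$ it has a hyperbolic metric whose three ends are quotients of the model tube by $\ell$ and $s_\sigma+i\theta_\sigma$. By Lemma \ref{l:page} we may assume, after an isotopy, that $F$ is totally geodesic and that its induced metric depends only on $\ell$. The \emph{block} $Y_\sigma$ is $W_\sigma$ cut open along $F$.

\subsection{The shears of the blocks}

\begin{proposition}\label{p:dense}
The linear combinations, with non-negative rational coefficients, of the functions $s_\sigma$ for admissible $\sigma$ are dense in $C^\infty(J)$.
\end{proposition}

\begin{proof}
Their closure $\mathcal K$ is a closed convex cone. Write $S=\sinh(\ell/4)$ and $c=\cosh(\ell/4)$. Fix a non-zero integer $\omega$, take $\sigma=(p,\omega p+1)$, and let $p\to+\infty$. By \eqref{e:expand} and \eqref{e:fill},
\[
p\,v_\sigma\to\frac{2\pi i}{\omega+ic},\qquad
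p^2\big(\alpha(\ell,v_\sigma)-\alpha(\ell,0)\big)\to-\frac{\pi^2S}{2(\omega+ic)^2},
\]
locally uniformly for complex $\ell$, and hence in $C^\infty(J)$. Taking imaginary parts gives
\[
p^2s_\sigma\to-\frac{\pi^2\omega Sc}{(\omega^2+c^2)^2}.
\]
Using both $\omega$ and $-\omega$, we see that $\mathcal K$ contains the closed linear span of the functions $Sc\,(1+c^2/\omega^2)^{-2}$. For large $\omega$ these have the expansion
\[
\sum_{j\geq0}(-1)^j(j+1)\,\omega^{-2j}Sc^{2j+1}.
\]
By induction the closed span contains every $Sc^{2j+1}$: subtract the earlier terms, multiply by $\omega^{2j}$, and let $\omega\to\infty$. On $J$ the function $Sc$ does not vanish and $c^2$ is a smooth coordinate. Since polynomials are dense in the smooth functions on an interval, $\mathcal K=C^\infty(J)$.
\end{proof}

\section{Examples}\label{s:examples}

We now glue blocks into closed manifolds, bound the fields over which their bent holonomies are defined, and prove the results of the introduction.

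\subsection{Gluing the blocks}
Let $\sigma_1,\dots,\sigma_n$ be admissible slopes. Glue $Y_{\sigma_1},\dots,Y_{\sigma_n}$ cyclically by the identity of $F$, and let $F_j$ be the copy of $F$ between the $j$-th block and the next. The result is a Dehn filling of the $n$-fold cyclic cover of $W$ dual to $F$. It has three ends, and in each of them the preimage of a meridian is a single curve $\mu$. Filling along these curves gives a closed oriented manifold $M=M(\sigma_1,\dots,\sigma_n)$. Let $L$ be the union of the cores of these last three solid tori.

For $\ell\in J$, let $\varrho_{\sigma,\ell}:\pi_1W\to\SL_2(\C)$ be the representation giving the holonomy of $W_\sigma$. Normalize it so that two fixed boundary curves generating $\pi_1F$ map to
\begin{equation}\label{e:normal}
\pm\begin{pmatrix}e^{\ell/2}&1\\0&e^{-\ell/2}\end{pmatrix},\qquad
\pm\begin{pmatrix}e^{\ell/2}&0\\ \ast&e^{-\ell/2}\end{pmatrix}.
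\end{equation}
The entry $\ast$ is determined by the trace of the third boundary curve. So $\varrho_{\sigma,\ell}$ is smooth in $\ell$, and neither its restriction to $\pi_1F$ nor the invariant plane $P_\ell$ depends on $\sigma$. We let $\SL_2(\C)$ act on $\R^4$ through $\mathrm{SO}(3,1)$.

\begin{lemma}\label{l:glue}
Let $M=M(\sigma_1,\dots,\sigma_n)$.
\begin{enumerate}
\item If $n$ is large enough, independently of the slopes, then $M$ is hyperbolic.
\item For $\ell\in J$, the metrics on the blocks form a book metric of length $\ell$, with angles $\theta_{\sigma_j}(\ell)$ and shear $s(\ell)=\sum_js_{\sigma_j}(\ell)$.
\item For each $\gamma\in\pi_1(M\smallsetminus L)$, the bent holonomy $\rho_{\ell,\bt}(\gamma)$ is given by a word, independent of $(\ell,\bt)$, in the matrices $c_{P_\ell}(\pm t_j)$ and $\varrho_{\sigma_j,\ell}(\delta)$ with $\delta\in\pi_1W$. In particular it is smooth in $(\ell,\bt)$.
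\end{enumerate}
\end{lemma}

\begin{proof}
(1) Lift the chosen cusp sections to the cyclic cover of $W$. The slopes $\sigma_j$ keep their lengths, which exceed $2\pi$, and the length of $\mu$ is $n$ times that of a meridian of $W$. For large $n$, the $2\pi$-theorem of Gromov and Thurston \cite{BH} gives $M$ a negatively curved metric. By geometrization \cite{MT}, $M$ is hyperbolic.

(2) The blocks are glued by isometries of their totally geodesic boundaries, so the metric is hyperbolic. In a given end, choose the tube coordinates of the various $W_\sigma$ so that $F$ is $\{\phi=0\}$ and $z$ restricts to the same function on $F$. The end of $Y_\sigma$ is then the wedge $0\leq\phi\leq\theta_\sigma$ modulo $\ell$. The point $\zeta+s_\sigma+i\theta_\sigma$ of its upper face is glued to the point $\zeta$ of the lower face of the next wedge. So $\mu$ translates by $\sum_j(s_{\sigma_j}+i\theta_{\sigma_j})$.

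(3) Fix a lift $\widetilde F$ of $F$ in each $\widetilde W_\sigma$, stabilized by $\pi_1F$. By our normalization, the developing maps $\dev_\sigma$ agree on it. Identify each lift of a block $Y_\sigma$ in the universal cover of $M\smallsetminus L$ with a lift in $\widetilde W_\sigma$. On that lift $\Phi_\bt=g\circ\dev_\sigma$ for some matrix $g$, and we take $g=I$ on a base lift. Suppose that two lifts, of types $\sigma$ and $\sigma'$, are glued over $F_j$ by the map $\delta'\delta^{-1}:\delta\widetilde F\to\delta'\widetilde F$. Their matrices satisfy
\[
g'=g\,\varrho_{\sigma,\ell}(\delta)\,c_{P_\ell}(\pm t_j)\,\varrho_{\sigma',\ell}(\delta')^{-1}.
\]
The elements $\delta,\delta'$ depend only on the topology. Following the chain of lifts from the base lift to its $\gamma$-translate gives the word.
\end{proof}

\subsection{Fields of definition}

\begin{lemma}\label{l:degree}
For each finite set $\mathcal S$ of admissible slopes there is a constant $C_{\mathcal S}$ with the following property. Let $\sigma_1,\dots,\sigma_n\in\mathcal S$, and let $\ell\in J$ be an isolated zero of $s=\sum_js_{\sigma_j}$. Suppose that Lemma \ref{l:closing} applies at $\ell$, and let $\bt$ be the parameter it provides. Then $\rho_{\ell,\bt}$ takes values in $\GL_4(k)$ for a number field $k$ of degree at most $C_{\mathcal S}n^2$.
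\end{lemma}

\begin{proof}
We use the following consequence of B\'ezout's theorem. An isolated complex solution of a polynomial system over a subfield $k_0\subset\C$ generates an extension of $k_0$ of degree at most the product of the degrees of the equations. Indeed, its conjugates over $k_0$ are also isolated solutions. All bounds below may depend on $\mathcal S$.

Consider $e^{\ell/4}$ and, for each $\sigma=(p,q)\in\mathcal S$, the numbers
\[
y_\sigma=e^{v_\sigma/4},\qquad a_\sigma=e^{i\alpha(\ell,v_\sigma)/2},\qquad b_\sigma=e^{i\alpha(v_\sigma,\ell)/2}.
\]
They satisfy three Laurent polynomial equations over $\Q$: the square of \eqref{e:alpha}, the same equation with $\ell$ and $v$ exchanged, and $b_\sigma^{2p}y_\sigma^{4q}=1$. The complex conjugates $\bar y_\sigma,\bar a_\sigma,\bar b_\sigma$, which we treat as separate unknowns, satisfy the same equations.

The numbers $\alpha(\ell,v_\sigma)$ and $\alpha(v_\sigma,\ell)$ are small and non-zero, and \eqref{e:fill} has a unique small solution. Hence near our point the solutions of this system form a curve, parametrized by complex $\ell$. On that curve the further equation
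\[
\prod_{j=1}^na_{\sigma_j}\bar a_{\sigma_j}=1
\]
reads $e^{s(\ell)}=1$, where $s$ is extended holomorphically. So our point is an isolated solution of the enlarged system. Only the last equation has unbounded degree, namely $2n$. The unknowns therefore generate a number field $k_1$ of degree $O(n)$, which is stable under complex conjugation.

Each $\varrho_{\sigma,\ell}$ is an isolated solution of a system of bounded size and degree over $k_1$. This system consists of the relations of $\pi_1W$ in $\SL_2$, the normalization \eqref{e:normal}, and the traces of the six longitudes. The traces locally determine the conjugacy class, and \eqref{e:normal} determines the representation within it. So the matrix entries of the $\varrho_{\sigma,\ell}$, their complex conjugates, and $i$ lie in an extension $k_2$ of $k_1$ of bounded degree. Since $e^{i\theta_\sigma}=a_\sigma/\bar a_\sigma$, the field $k_2$ contains $\cos\theta_\sigma$ and $\sin\theta_\sigma$. The normal line of $P_\ell$ is the fixed space of $\pi_1F$, so it is defined over $k_2$.

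By Lemma \ref{l:glue}(3), $\rho_{\ell,\bt}$ has entries in $k=k_2(e^t)$. By Lemma \ref{l:closing}, $[k:k_2]\leq n$.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
We first choose a one-parameter family of shear functions with $N$ zeros.

\begin{lemma}\label{l:choice}
There are combinations $u_0,u_1$ of the $s_\sigma$ with non-negative integer coefficients, and a number $x_0>0$, with the following properties. For $x$ near $x_0$, the function $u_0+xu_1$ has simple zeros $\ell_1(x)<\dots<\ell_N(x)$ in the interior of $J$, depending smoothly on $x$. For $i<j$, the function
\[
f_{ij}(x)=\frac{48}{\pi^2}\int_{\ell_i(x)}^{\ell_j(x)}(u_0+xu_1)\,d\ell
\]
satisfies $\mathcal W(f_{ij})(x_0)\neq0$.
\end{lemma}

\begin{proof}
By the implicit function theorem, these properties are open conditions on $(u_0,u_1)\in C^\infty(J)^2$. They are also preserved when both functions are multiplied by the same positive integer. By Proposition \ref{p:dense}, it suffices to find any smooth pair that has them.

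Choose $a_1<\dots<a_N$ in the interior of $J$. Let $u_1=-1$, and let $u_0$ be a smooth function equal to $1+\frac1j\log(1+\ell-a_j)$ near $a_j$ for each $j$. For $x$ near $1$ we get simple zeros $\ell_j(x)=a_j-1+e^{j(x-1)}$, and $f_{ij}'=\frac{48}{\pi^2}(\ell_i-\ell_j)$. So $f_{ij}$ is analytic and is not a rational function. The $42$ functions defining $\mathcal W(f_{ij})$ are then analytic and linearly independent, so their Wronskian has isolated zeros. Take $x_0$ near $1$, avoiding these zeros for all $i<j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Take $u_0,u_1,x_0$ from Lemma \ref{l:choice}, and let $\mathcal S$ be the finite set of slopes occurring in $u_0$ and $u_1$. Let $H$ be a large integer. By Lemma \ref{l:det} there is a positive integer $m=Hx_0+O(1)$ such that, for $x=m/H$, no $f_{ij}(x)$ is rational with denominator at most $H^{10}$.

Write $Hu_0+mu_1$ as a sum of functions $s_\sigma$ by expanding $u_0$ and $u_1$. List the slopes, with multiplicity, as a word $w$, and let $w'$ be the same word read backwards. Set $M=M(ww'ww')$. The number $n$ of blocks lies between two positive constant multiples of $H$, and the shear is
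\[
s=4H(u_0+xu_1).
\]
For large $H$ the manifold $M$ is hyperbolic by Lemma \ref{l:glue}, and the total angle exceeds $2\pi$ throughout $J$. The angles have the symmetry required in Lemma \ref{l:closing}. That lemma and Proposition \ref{p:convex} give a convex projective structure on $M$ at each zero $\ell_j(x)$ of $s$. Let $\rho_j$ be its holonomy. These structures are strictly convex because $\pi_1M$ is Gromov hyperbolic \cite{Ben04}.

Suppose that $\rho_i$ and $\rho_j$ are virtually connected for some $i<j$. By Lemma \ref{l:degree} they are both defined over a number field of degree $O(H^4)$. By Proposition \ref{p:order}, $\cs(\rho_j)-\cs(\rho_i)$ has order $O(H^8)$. On the other hand, Lemma \ref{l:glue} and Theorem \ref{t:cs} give
\[
\cs(\rho_j)-\cs(\rho_i)=\pm Hf_{ij}(x)\quad\text{in }\C/\Z .
\]
So $f_{ij}(x)$ is rational with denominator $O(H^9)$. The implied constant does not depend on $H$, so for large $H$ this contradicts the choice of $m$. Hence no two of $\rho_1,\dots,\rho_N$ are virtually connected. The last assertion of the theorem follows because holonomy is continuous on $\mathfrak C(M')$.
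\end{proof}

\begin{proof}[Proof of Corollary \ref{c:domain}]
Apply Theorem \ref{t:main} with $N=2$. At least one of the two holonomies, say $\rho$, is not virtually connected to the hyperbolic holonomy. Let $\Omega$ be the domain divided by $\rho(\pi_1M)$. By Mostow rigidity $\Omega$ is not an ellipsoid, so $\rho(\pi_1M)$ is Zariski dense \cite{Ben00}. The Lie algebra of the automorphism group of $\Omega$ is then a proper ideal of $\mathfrak{sl}_4(\R)$, so this group is discrete. Hence every group $\Gamma$ dividing $\Omega$ shares a finite index subgroup with $\rho(\pi_1M)$.

Suppose that the inclusion of $\Gamma$ were a deformation of a uniform lattice of $\mathrm{PO}(3,1)$. Restricting the deformation to the common subgroup and applying Mostow rigidity again, we would find that $\rho$ is virtually connected to the hyperbolic holonomy. This is a contradiction.
\end{proof}

\end{document}
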